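\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\swapnumbers
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{rem*}{Remark}
\def\R{\mathbf R}\def\Z{\mathbf Z}\def\Q{\mathbf Q}
\def\D{\mathscr D}\def\F{\mathscr F}\def\H{\mathscr H}\def\B{\mathscr B}
\def\se{\subseteq}\def\Is{\mathrm{Is}}\def\Ind{\mathrm{Ind}}
\def\la{\langle}\def\ra{\rangle}\def\dd{\,\mathrm d}

\begin{document}

\title[Splitting and rigidity]{Geometric splitting for arbitrary metric spaces\\ and rigidity of induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a de Rham decomposition theorem for all complete metric spaces, with no assumption on curvature, dimension, local compactness or connectedness. Every such space has a canonical Hilbert factor, and away from it any two product decompositions have a common refinement. A separable complete metric space is thus, in a unique way, the product of a Hilbert space and an integral of irreducible spaces. It follows that the space induced from an action of a lattice on an irreducible space other than the line determines both the lattice and the action. The Appendix answers Ulam's question on isometric squares for complete spaces: square roots are unique for proper spaces, but not for separable CAT(0) spaces.
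\end{abstract}
\maketitle

\section{Introduction}

\subsection{Splitting}
De Rham proved in 1952 that a complete simply connected Riemannian manifold is, in only one way, the product of a Euclidean space and of irreducible manifolds~\cite{deRham}. This is the reason why rigidity theory can treat one irreducible factor at a time. The most general form of the theorem known to us is the following; the affine rank of a space is at most its topological dimension.

\begin{thm}[Foertsch--Lytchak~\cite{FL}]\label{thm_FL}
A geodesic metric space of finite affine rank is a product $Y_0\times Y_1\times\cdots\times Y_n$, where $Y_0$ is Euclidean and the other $Y_i$ are irreducible and not isometric to $\R$. The decomposition is unique up to the order of $Y_1,\ldots,Y_n$.
\end{thm}

The spaces used in geometric superrigidity lie outside this theorem. In Monod's work~\cite{Monod}, an action of a lattice $\Gamma<G$ on a space $X$ is induced to a $G$-action on a space of $L^2$ maps $G/\Gamma\to X$, and a splitting theorem is applied inside the latter. Such a space is infinite-dimensional and typically has no irreducible factor at all. We shall determine all product decompositions of such spaces, and indeed of every complete metric space.

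\smallskip
We use the following terminology. \textbf{(i)}~A product $A\times B$ carries the metric $(d_A^2+d_B^2)^{1/2}$. A \emph{splitting} of $X$ is an isometry $X\cong A\times B$. The pseudo-metric on $X$ obtained by pulling back $d_A$ is called a \emph{factor} of $X$, and two splittings are identified when they give the same factors.

\textbf{(ii)}~A space is \emph{irreducible} if it has more than one point and admits no splitting in which both $A$ and $B$ have more than one point. It \emph{has no Euclidean factor} if it admits no splitting $\R\times B$. Hilbert spaces are real and of any dimension, including zero.

\begin{thm}\label{thm_main}
Let $X$ be any complete metric space. There is a unique splitting $X=E\times X'$ in which $E$ is a Hilbert space and $X'$ has no Euclidean factor. Every splitting of $X$ is the product of an orthogonal splitting of $E$ and a splitting of $X'$, and $\Is(X)=\Is(E)\times\Is(X')$.

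The factors of $X'$ form a complete Boolean algebra for the pointwise order. In particular, if $X'=A\times B=C\times D$, then there is a splitting $X'=X_1\times X_2\times X_3\times X_4$ with
$$A=X_1\times X_2,\quad B=X_3\times X_4,\quad C=X_1\times X_3,\quad D=X_2\times X_4.$$
\end{thm}

\begin{rem*}
Completeness cannot be dropped. The space $\Q^2$ has no Euclidean factor, yet its splittings along two different pairs of orthogonal rational lines have no common refinement.
\end{rem*}

For separable spaces we obtain a decomposition into irreducibles, in which the product becomes an integral in the sense of~\cite[\S5]{Monod}; see Section~\ref{sec_fields} for the definition. A \emph{similarity} is a bijection multiplying all distances by a positive constant.

\begin{thm}\label{thm_integral}
Every complete separable metric space is isometric to
$$E\times\int_\Omega X_\omega\dd\mu(\omega),$$
where $E$ is a Hilbert space and the spaces $X_\omega$ are irreducible and not isometric to~$\R$.

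This decomposition is unique. More precisely, such an integral has no Euclidean factor, and every isometry $\Phi$ from it onto another such integral $\int_{\Omega'}Y_\eta\dd\nu(\eta)$ has the form
$$(\Phi f)(\theta\omega)=\varphi_\omega(f(\omega))\qquad(\text{a.e. }\omega),$$
where $\theta:\Omega\to\Omega'$ is an isomorphism of measure classes and $\varphi_\omega:X_\omega\to Y_{\theta\omega}$ is a similarity of ratio $(\mathrm d\mu/\mathrm d\theta^*\nu)^{1/2}(\omega)$.
\end{thm}

Recall that a space is \emph{proper} if its closed balls are compact.

\begin{cor}\label{cor_proper}
Every proper metric space is the product of some $\R^k$ and of an $\ell^2$-product of countably many irreducible spaces not isometric to $\R$. These factors are unique up to order. If the space is geodesic, all but finitely many of them are compact.
\end{cor}

\subsection{Rigidity}
The splitting theorem of~\cite{Monod} concerns actions of a product of groups on CAT(0) spaces, and requires the action not to be evanescent. Without any such assumption, one still has a canonical decomposition.

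\begin{cor}\label{cor_groups}
Let $G=G_1\times\cdots\times G_n$ act by isometries on a complete metric space $X$ with no Euclidean factor. There is a unique $G$-invariant splitting $X=\prod_{J\se\{1,\ldots,n\}}X_J$ such that $G_i$ acts trivially on $X_J$ for $i\notin J$, whilst for $j\in J$ the group $G_j$ acts trivially on no non-trivial factor of $X_J$.
\end{cor}

In these terms, Theorem~9 of~\cite{Monod} says that only the singletons $J$ contribute when $X$ is CAT(0) and the action is minimal, continuous and non-evanescent.

\smallskip
We turn to induction. Let $\Gamma$ be a uniform lattice in a locally compact second countable group $G$, acting by isometries on a complete separable metric space $X$. The \emph{induced space} $\Ind_\Gamma^GX$ consists of the measurable maps $f:G\to X$ with $f(g\gamma^{-1})=\gamma f(g)$ which are square-integrable on a relatively compact fundamental domain. It carries the $L^2$ metric for the invariant probability measure on $G/\Gamma$, and $G$ acts by left translation~\cite[\S5.4]{Monod}.

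Linear induction loses information. For instance, non-conjugate lattices can have isomorphic representations $L^2(G/\Gamma)$, see~\cite{Sunada}. Among irreducible spaces, the line is the only one for which this happens:

\begin{thm}\label{thm_induction}
Let $\Gamma,\Lambda<G$ be uniform lattices acting by isometries on complete separable metric spaces $X$ and $Y$ respectively. Assume that $X$ and $Y$ are irreducible and not isometric to $\R$.

If $\Ind_\Gamma^GX$ and $\Ind_\Lambda^GY$ are $G$-equivariantly isometric, then $\Lambda=a^{-1}\Gamma a$ for some $a\in G$, and there is an isometry $\varphi:X\to Y$ with $\varphi(\gamma x)=a^{-1}\gamma a\,\varphi(x)$ for all $\gamma\in\Gamma$ and $x\in X$.
\end{thm}

Finally, Ulam asked whether a metric space is determined by its square~\cite[Problem~77]{Scottish}. Fournier~\cite{Fournier} gave a counter-example with incomplete spaces. As far as we know, the question for complete spaces has remained open.

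\begin{thm}\label{thm_Ulam}
(i)~If $X,Y$ are proper metric spaces and $X^n$ is isometric to $Y^n$ for some $n\geq1$, then $X$ is isometric to $Y$.

(ii)~There are non-isometric complete separable CAT(0) spaces $X,Y$ such that $X\times X$ is isometric to $Y\times Y$.
\end{thm}

\subsection{Comments}
The main tool is a linearization which makes sense for every metric space. The squared distance is a quadratic form, in general indefinite, on a vector space containing $X$, and splittings become symmetric projections. Positivity is recovered on exactly the subspace where it is needed.

All the results concern the splitting side of~\cite{Monod}. We prove no new extension theorem for homomorphisms; in particular we do not treat lattices in simple groups, nor superrigidity for evanescent actions.

\medskip
\textbf{Related results.} Apart from Theorem~\ref{thm_FL}, uniqueness of product decompositions is known for Riemannian manifolds that are not simply connected (Eschenburg--Heintze~\cite{EH}), for compact metric spaces (Moszy\'nska~\cite{Mos}), for Euclidean lattices (Eichler and Kneser~\cite{Kneser}), and for minimal proper CAT(0) spaces with finite-dimensional boundary (Caprace--Monod~\cite{CM}). The Hilbert factor of a complete CAT(0) space is constructed in~\cite[II.6.15]{BH}. Summands of Banach spaces are studied in~\cite{Behrends}. Isometries of spaces of $L^2$ maps into Riemannian manifolds have been studied by D.~Lenze.

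\medskip
\textbf{On the use of previous work.} The bilinear form below is the classical one attached to a kernel; on segments it is the quasi-linearization of Berg--Nikolaev~\cite{BN}. That a holonomy consists of translations is also the key point in the splitting theorem of~\cite{Monod}. We use the operator $pqp$ as in Halmos' theory of two subspaces~\cite{Halmos}, together with Kantorovich's integral Bernstein polynomials~\cite{Ferguson}. Section~\ref{sec_integrals} follows the pattern of von Neumann's reduction theory. The Appendix rests on the failure of K\"onig's theorem for measurable graphs, discovered by Laczkovich~\cite{Lacz}, and on a flux argument familiar from invariant matchings on the line~\cite{HPPS}.

\section{Informal Outline of the Reasoning}

\subsection{Splitting}
Embed $X$ in a vector space $V$ with a non-degenerate symmetric form such that $d^2(x,y)=\la y-x,y-x\ra$. A splitting is then a symmetric projection $p$ of $V$ with $x+p(y-x)\in X$ for all $x,y\in X$. We want any two of them, $p$ and $q$, to commute.

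A vector $(1-p)(y-x)$ can be based anywhere along the first factor of $p$. It follows that the error $pq(1-p)(y-x)$ can be based at \emph{every} point of $X$: it is a translation of $X$. The translations form a closed subgroup of a genuine Hilbert space. This subgroup is preserved by all integral polynomials in $pqp$, and these approximate every real constant on the open interval $(0,1)$. Hence the error spans a whole line of translations, which is a Euclidean factor.

\subsection{Rigidity}
In the absence of Euclidean factors, the factors of $X$ form a measure algebra over which $X$ disintegrates. This structure is intrinsic, so that all isometries respect it. For an induced space, it recovers the $G$-space $G/\Gamma$ and the fibre $X$.

\section{Geometric Preliminaries}

\subsection{}\label{sec_factor}
Metric spaces are non-empty. For a pseudo-metric $\delta$ on $X$, let $X/\delta$ be the associated metric space. Then $\delta$ is a factor if and only if $\delta\leq d$, the function $\delta'=(d^2-\delta^2)^{1/2}$ is a pseudo-metric, and the isometric map $X\to X/\delta\times X/\delta'$ is onto. When $X$ is complete, it suffices that this map has dense image. If $X$ is complete, proper or geodesic, then so is $X/\delta$ for every factor $\delta$.

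\subsection{}
Let $M(X)$ be the space of finitely supported functions $X\to\R$ of sum zero, with the symmetric bilinear form
$$\la m,m'\ra=-\tfrac12\sum_{x,y}m(x)m'(y)\,d^2(x,y).$$
Let $V=V(X)$ be the quotient of $M(X)$ by the radical of this form. Choose $o\in X$ and denote again by $x$ the class of $\mathbf 1_x-\mathbf 1_o$. We have
\begin{equation}\label{eq_form}
2\la y-x,w-z\ra=d^2(x,w)+d^2(y,z)-d^2(x,z)-d^2(y,w).
\end{equation}
In particular $\la y-x,y-x\ra=d^2(x,y)$, so that we may regard $X$ as a subset of $V$ containing $o=0$. Another choice of $o$ only translates this subset.

The vectors $v=y-x$ with $x,y\in X$ are called \emph{segments}, and we write $|v|=d(x,y)$. Segments span $V$; thus a vector orthogonal to all segments is zero. By~\eqref{eq_form}, the function $x\mapsto\la x,w\ra$ is continuous on $X$ for each $w\in V$. If $X$ is a Hilbert space, then $V(X)=X$ with its own scalar product.

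\begin{defi}
A \emph{splitting projection} is a linear map $p:V\to V$ which is idempotent, symmetric for $\la\cdot,\cdot\ra$, and satisfies $x+p(y-x)\in X$ for all $x,y\in X$.
\end{defi}

If $p$ is a splitting projection, then so is $1-p$, because $x+(1-p)(y-x)=y+p(x-y)$. Notice also that $p$ maps segments to segments.

\begin{lemma}\label{lemma_proj}
The formula $\delta_p(x,y)=|p(y-x)|$ defines a bijection between splitting projections and factors. The splitting associated to $p$ is $X=pX\times(1-p)X$, and $V(pX)=pV$.
\end{lemma}

\begin{proof}
Suppose that $X=A\times B$. The push-forward map $M(X)\to M(A)\oplus M(B)$ is onto and preserves the forms, since $d^2=d_A^2+d_B^2$. It therefore induces an isomorphism $V(X)\cong V(A)\oplus V(B)$, under which $X$ becomes $A+B$. The projection onto $V(A)$ is a splitting projection with $\delta_p=d_A$.

Conversely, let $p$ be a splitting projection. Then $pX$ and $(1-p)X$ are orthogonal subsets of $X$. Their sum is $X$ because $px+(1-p)y=y+p(x-y)$. This is a splitting, with first factor $\delta_p$. Finally, the number $\la p(y-x),w-z\ra$ is given by~\eqref{eq_form} with $\delta_p$ in place of $d$. Thus $\delta_p$ determines $p$.
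\end{proof}

\subsection{}\label{sec_translations}
The group of \emph{translations} of $X$ is
$$T=T(X)=\{\tau\in V: X+\tau=X\}.$$
Every translation is a segment. Let $\R T\se V$ be the linear span of $T$.

\begin{lemma}\label{lemma_T}
(i)~The form is positive definite on $\R T$. Moreover, $|\la v,\tau\ra|\leq|v|\,\la\tau,\tau\ra^{1/2}$ for every segment $v$ and every $\tau\in\R T$.

(ii)~If $X$ is complete, then $T$ is complete for the resulting norm.

(iii)~Every splitting projection preserves $T$.
\end{lemma}

\begin{proof}
(i)~Let $v=y-x$ and $\tau\in T$. The triangle inequality for the points $x,y,y\pm\tau$ reads $|v\pm\tau|\leq|v|+|\tau|$. Squaring gives $|\la v,\tau\ra|\leq|v||\tau|$. This inequality and $\la\tau,\tau\ra\geq0$ extend by homogeneity to rational combinations of translations, and then to real combinations by continuity in the coefficients. If $\tau\in\R T$ satisfies $\la\tau,\tau\ra=0$, it is thus orthogonal to all segments and hence vanishes.

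(ii)~Let $(\tau_n)$ be a Cauchy sequence in $T$. For each $x\in X$, the sequence $x+\tau_n$ converges to some $x^+\in X$, and $\la x^+-x,w\ra=\lim\la\tau_n,w\ra$ for all $w\in V$. Therefore $\tau=x^+-x$ does not depend on $x$, and $X+\tau\se X$. The same argument for $-\tau_n$ gives $X-\tau\se X$. Thus $\tau\in T$, and $|\tau-\tau_n|=d(x^+,x+\tau_n)$ tends to zero.

(iii)~For $\tau\in T$ and $x\in X$ we have $x\pm p\tau=x+p((x\pm\tau)-x)\in X$.
\end{proof}

Assume that $X$ is complete and let $\H$ be the Hilbert space completion of $\R T$. Then $T$ is a closed subgroup of $\H$. Hence
$$E=E(X)=\{\tau\in T:\ t\tau\in T\text{ for all }t\in\R\}$$
is a closed linear subspace of $\H$, and thus a Hilbert space contained in $V$.

\section{A General Splitting Theorem}

In this section $X$ is a complete metric space.

\subsection{}
The following is the key step.

\begin{prop}\label{prop_key}
For any two splitting projections $p,q$ we have $pq(1-p)V\se E$.
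\end{prop}

\begin{proof}
It suffices to consider $\tau=pq(1-p)v$ for a segment $v=y-x$.

We first claim that $\tau\in T$. Let $z\in X$. The points
$$z'=z+(1-p)(x-z),\qquad z''=z+(1-p)(y-z)$$
belong to $X$, and $z''-z'=(1-p)v$. Hence $w=z'+q(1-p)v$ belongs to $X$. Since $p(z'-z)=0$, it follows that
$$z+\tau=z+p(w-z)\in X.$$
Exchanging $x$ and $y$ gives $z-\tau\in X$, which proves the claim.

By Lemma~\ref{lemma_T}, the maps $p$ and $q$ preserve $T$ and extend from $\R T$ to orthogonal projections of $\H$. Thus $S=pqp$ is a self-adjoint operator on $\H$ with $0\leq S\leq1$ and $ST\se T$.

Next, we claim that $\tau$ is orthogonal to $\ker S$ and to $\ker(1-S)$. By Lemma~\ref{lemma_T}(i), the functional $\la v,\cdot\ra$ on $\R T$ extends to a continuous functional $\ell$ on $\H$. The identity
$$\la\tau,\eta\ra=\ell\big((1-p)qp\,\eta\big)$$
holds for $\eta\in\R T$ by symmetry of $p$ and $q$, and therefore for all $\eta\in\H$. If $S\eta=0$, then $qp\eta=0$. If $S\eta=\eta$, then $p\eta=\eta=q\eta$. In both cases $(1-p)qp\,\eta=0$, as claimed. In other words, the spectral measure of $\tau$ for $S$ is carried by the open interval $(0,1)$.

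Now fix $t\in\R$ and consider the polynomials with integer coefficients
$$P_n(s)=\sum_{k=1}^{n-1}\Big\lfloor t\binom nk\Big\rfloor s^k(1-s)^{n-k}.$$
Since $\binom nk\geq n$ in this range, we have for all $s\in[0,1]$
$$\big|P_n(s)-t\big(1-s^n-(1-s)^n\big)\big|\ \leq\ \sum_{k=1}^{n-1}s^k(1-s)^{n-k}\ \leq\ \frac1n.$$
Thus the $P_n$ are uniformly bounded on $[0,1]$ and converge to $t$ at each point of $(0,1)$. By the spectral theorem, $P_n(S)\tau$ converges to $t\tau$ in $\H$. But $P_n(S)\tau$ lies in the closed subgroup $T$. Therefore $t\tau\in T$ for all $t$, that is, $\tau\in E$.
\end{proof}

\subsection{}\label{sec_Hilbert}
We now prove the first half of Theorem~\ref{thm_main}. For $v\in V$, the functional $\la v,\cdot\ra$ is bounded on $E$ by Lemma~\ref{lemma_T}(i); let $ev\in E$ be the vector representing it. Then $e$ is a symmetric idempotent with range $E$. It is a splitting projection because $E\se T$. We obtain a splitting
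$$X=E\times X',\qquad X'=(1-e)X.$$

If a complete space has $E\neq0$, it therefore has a Euclidean factor. Conversely, in a splitting $H\times B$ with $H$ a Hilbert space, all vectors of $H=V(H)$ are translations, so that $H\se E$. Hence \emph{a complete space has no Euclidean factor if and only if its space $E$ vanishes.} This is the case for $X'$, since $E(X')\se E\cap(1-e)V=0$.

Let $p$ be any splitting projection. It preserves $E$ by Lemma~\ref{lemma_T}(iii). Thus $pe=epe$ is symmetric, and so
\begin{equation}\label{eq_central}
pe=ep.
\end{equation}
Hence $p$ is the sum of an orthogonal projection of $E$ and of a splitting projection of $X'$. This describes the splittings of $X$.

For uniqueness, suppose that $pX$ is a Hilbert space and that $(1-p)X$ has no Euclidean factor. Then $pV\se E$, and $(1-p)E\se E((1-p)X)=0$. It follows that $ep=p$ and $pe=e$, whence $p=e$. By uniqueness, every isometry of $X$ preserves $\delta_e$ and $\delta_{1-e}$. Therefore $\Is(X)=\Is(E)\times\Is(X')$.

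\subsection{}\label{sec_Boole}
For the second half of Theorem~\ref{thm_main}, we may assume $E=0$. Let $\B$ be the set of splitting projections. For $p,q\in\B$, Proposition~\ref{prop_key} gives $pq=pqp$. This map is symmetric, and hence $pq=qp$. Moreover $pq\in\B$, because
$$x+pq(y-x)=x+p(z-x)\quad\text{for}\quad z=x+q(y-x)\in X.$$
Thus $\B$ is a Boolean algebra of commuting idempotents. The common refinement of the splittings $p$ and $q$ is given by $pq$, $p(1-q)$, $(1-p)q$ and $(1-p)(1-q)$.

The order of $\B$ is the pointwise order of factors. Indeed, if $p=pq$, then $\delta_q^2=\delta_p^2+\delta_{q-p}^2\geq\delta_p^2$. Conversely, suppose that $\delta_p\leq\delta_q$. For every segment $v$, the segment $u=p(1-q)v$ satisfies $|u|=|pu|\leq|qu|=0$, so that $p=pq$.

It remains to prove completeness, which we record in a more precise form.

\begin{lemma}\label{lemma_complete}
Every upward directed family $(p_i)$ in $\B$ has a supremum $p$, and $\delta_p=\sup_i\delta_{p_i}$.
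\end{lemma}

\begin{proof}
Let $v=y-x$ be a segment. For $p_i\leq p_j$, the squared distance between $x+p_iv$ and $x+p_jv$ is $|p_jv|^2-|p_iv|^2$. The net $|p_iv|^2$ is increasing and bounded by $|v|^2$. Hence $x+p_iv$ is a Cauchy net in $X$; let $z$ be its limit. Then $\la p_iv,w\ra\to\la z-x,w\ra$ for all $w\in V$.

By linearity and non-degeneracy, there is thus a linear map $p:V\to V$ with $\la pv,w\ra=\lim_i\la p_iv,w\ra$ for all $v,w\in V$. It is symmetric, and $x+p(y-x)=z\in X$ in the above notation. For any $r\in\B$ we have
$$\la rpv,w\ra=\lim_i\la p_iv,rw\ra=\lim_i\la rp_iv,w\ra.$$
Taking $r=p_j$ gives $p_jp=p_j$, and passing to the limit in $j$ gives $p^2=p$. Thus $p\in\B$ is an upper bound. If $r$ is another upper bound, the same formula gives $rp=p$. Finally, $|pv|=d(x,z)=\lim_i|p_iv|$.
\end{proof}

This completes the proof of Theorem~\ref{thm_main}.\hfill\qedsymbol

\section{Integrals and their Factors}\label{sec_integrals}

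\subsection{}\label{sec_fields}
Let $(\Omega,\mu)$ be a standard Borel space with a finite measure. A \emph{field of metric spaces} is given by a countable set $\D$ and by pseudo-metrics $d_\omega$ on $\D$ such that $\omega\mapsto d_\omega(f,g)$ is in $L^2(\Omega)$ for all $f,g\in\D$. The fibre $X_\omega$ is the completion of $\D/d_\omega$.

The \emph{integral} $X=\int_\Omega X_\omega\dd\mu(\omega)$ is the set of sections $s(\omega)\in X_\omega$ such that $\omega\mapsto d_\omega(s(\omega),f)$ is in $L^2(\Omega)$ for all $f\in\D$, modulo null sets. Its metric is
$$d^2(s,s')=\int_\Omega d_\omega^2(s(\omega),s'(\omega))\dd\mu(\omega).$$
As for ordinary $L^2$ spaces, $X$ is complete and separable, and the \emph{simple} sections, which take finitely many values in $\D$, are dense. We may enlarge $\D$ by countably many elements of $X$ without changing the fibres or the integral. An $\ell^2$-product of countably many pointed spaces is an integral over an atomic measure, after rescaling the fibres.

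Every measurable set $S\se\Omega$ gives a splitting $X=\int_SX_\omega\times\int_{\Omega\setminus S}X_\omega$. We denote the corresponding projection by $p_S$. For $v,w\in V(X)$, there is a unique function $[v,w]\in L^1(\Omega)$ with
$$\la p_Sv,w\ra=\int_S[v,w]\dd\mu\qquad\text{for all }S.$$
For segments, $[v,w](\omega)$ is the expression~\eqref{eq_form} computed in $X_\omega$; the general case follows by bilinearity.

\subsection{}
A family of factors $\delta_\omega$ of $X_\omega$ is called measurable if $\delta_\omega(f,g)$ is measurable in $\omega$ for all $f,g\in\D$.

\begin{lemma}\label{lemma_local}
(i)~If $(\delta_\omega)$ is a measurable family of factors, then $\delta^2=\int\delta_\omega^2\dd\mu$ defines a factor $\delta$ of $X$, which determines $\delta_\omega$ almost everywhere.

(ii)~If a splitting projection $q$ of $X$ commutes with every $p_S$, then $\delta_q$ is of this form.
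\end{lemma}

\begin{proof}
(i)~Both $\delta$ and $\delta'$ are pseudo-metrics. Given $f,g\in X$, let $h(\omega)$ be the point of $X_\omega$ at $\delta_\omega$-distance zero from $g(\omega)$ and at $\delta'_\omega$-distance zero from $f(\omega)$. For $k\in\D$ we have $d_\omega^2(h,k)=\delta_\omega^2(g,k)+\delta'^2_\omega(f,k)$, so that $h\in X$. Thus $\delta$ is a factor. The $\delta$-distance from $f$ to the section equal to $g$ on $S$ and to $f$ elsewhere has square $\int_S\delta_\omega^2(f,g)\dd\mu$. This determines $\delta_\omega$.

(ii)~Enlarge $\D$ so that it is dense in $X$, contains $o$, and is closed under the operation $(f,g)\mapsto f+q(g-f)$. It then contains $qf$ and $(1-q)f$ for each $f\in\D$. Define pseudo-metrics on $\D$ by
$$\delta_\omega(f,g)=d_\omega(qf,qg),\qquad\delta'_\omega(f,g)=d_\omega\big((1-q)f,(1-q)g\big).$$
Since $q$ commutes with every $p_S$, we have $[qv,(1-q)v]=0$ for all $v$. Taking $v=g-f$ gives $\delta_\omega^2+\delta'^2_\omega=d_\omega^2$ on $\D$, for almost every $\omega$. In particular, both pseudo-metrics extend continuously to $X_\omega$. Moreover, $h=f+q(g-f)$ satisfies $\delta_\omega(h,g)=0=\delta'_\omega(h,f)$ almost everywhere. Thus $X_\omega\to X_\omega/\delta_\omega\times X_\omega/\delta'_\omega$ has dense image, and $\delta_\omega$ is a factor by Section~\ref{sec_factor}. The identity $\delta_q^2=\int\delta_\omega^2\dd\mu$ holds on $\D$, and hence on $X$.
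\end{proof}

\begin{prop}\label{prop_irreducible}
Assume that every $X_\omega$ has more than one point. The following are equivalent:

(a)~Almost every $X_\omega$ is irreducible and not isometric to $\R$.

(b)~$X$ has no Euclidean factor and all its splitting projections are of the form~$p_S$.
\end{prop}

\begin{proof}
Assume (a), and let $q$ be a splitting projection commuting with every $p_S$. Write $\delta_q$ as in Lemma~\ref{lemma_local}. Almost every $\delta_\omega$ is either $0$ or $d_\omega$. Hence $q=p_S$, where $S$ is the measurable set on which $\delta_\omega=d_\omega$.

By~\eqref{eq_central}, this applies to $e$, say $e=p_S$. We claim that $S$ is null. Since $p_SV=E$, we may enlarge $\D$ so that it is closed under the operations
$$(f,g)\longmapsto h=f+t\,p_S(g-f)\qquad(t\in\Q).$$
For all $k,l\in\D$ we have $[h-f,l-k]=t\,[g-f,l-k]$ almost everywhere on $S$. As $\D$ is dense in the fibres, this means that $h(\omega)=f(\omega)+t(g(\omega)-f(\omega))$ in $V(X_\omega)$. So, for almost every $\omega\in S$, the image of $\D$ is a rational affine subspace of $V(X_\omega)$. The form is positive definite on its direction, which consists of segments. Its completion $X_\omega$ is therefore a Hilbert space. The only irreducible Hilbert space is $\R$, and the claim follows.

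Thus $E=0$. By Section~\ref{sec_Boole}, every splitting projection now commutes with all $p_S$, and (b) follows.

\smallskip
Assume (b). After discarding a null set, the functions $d_\omega(f,g)$ are Borel. Consider the pairs $(\omega,\delta)\in\Omega\times\R^{\D\times\D}$ such that $0\leq\delta\leq d_\omega$, both $\delta$ and $\delta'=(d_\omega^2-\delta^2)^{1/2}$ are non-zero pseudo-metrics, and
$$\inf_{h\in\D}\big(\delta(h,g)+\delta'(h,f)\big)=0\qquad\text{for all }f,g\in\D.$$
They form a Borel set, whose projection to $\Omega$ is the set $S$ of all $\omega$ with $X_\omega$ reducible. By the Jankov--von Neumann theorem~\cite[18.1]{Kechris}, the set $S$ is $\mu$-measurable and we can select $\delta_\omega$ measurably on it. Set $\delta_\omega=0$ outside $S$. By Lemma~\ref{lemma_local}(i) and (b), almost every $\delta_\omega$ is $0$ or $d_\omega$. Hence $S$ is null.

Likewise, consider the pairs $(\omega,\iota)\in\Omega\times\R^\D$ such that $\iota$ is isometric for $d_\omega$, has dense image and vanishes at a fixed element of $\D$. They form a Borel set projecting onto the set $S'$ where $X_\omega$ is isometric to $\R$. A measurable selection identifies $\int_{S'}X_\omega$ with $L^2(S')$. Since $X$ has no Euclidean factor, $S'$ is null.
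\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{thm_integral}, existence]
By Theorem~\ref{thm_main}, we may assume that $X$ has no Euclidean factor, and also that it has more than one point. Let $\B$ be its Boolean algebra and let $\D\se X$ be countable and dense. By Lemma~\ref{lemma_complete}, the functions $m_{f,g}(p)=\delta_p^2(f,g)$ are completely additive measures on $\B$. Choose constants $c_{f,g}>0$ such that $\mu=\sum_{f,g\in\D}c_{f,g}m_{f,g}$ has total mass one. Then $\mu(p)>0$ for all $p\neq0$, so that $(\B,\mu)$ is a measure algebra.

This algebra is separable. Indeed,
$$\mu(p\triangle q)=\sum_{f,g\in\D}c_{f,g}\,d^2\big(f+p(g-f),\,f+q(g-f)\big),$$
so that it embeds in a countable $\ell^2$-product of separable spaces. It is therefore the measure algebra of a standard probability space $(\Omega,\mu)$. We write $p_S$ for the element of $\B$ corresponding to $S\se\Omega$.

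Let $d_\omega^2(f,g)$ be the density of $m_{f,g}$ with respect to $\mu$. For every $S$, the function
$$\Big(\int_Sd_\omega^2(f,g)\dd\mu\Big)^{1/2}=\delta_{p_S}(f,g)$$
satisfies the triangle inequality. Applying this to sets $S$ on which the three densities involved are nearly constant, we see that $d_\omega$ is a pseudo-metric on $\D$ for almost every $\omega$. It is non-zero because $\sum c_{f,g}d_\omega^2(f,g)=1$. We have defined a field $(X_\omega)$.

To the simple section taking the value $f_j$ on $S_j$, associate the vector $\sum_jp_{S_j}f_j$. This vector belongs to $X$, as one sees by applying the definition of a splitting projection once for each $j$. The resulting map is isometric, and its image contains $\D$. It thus extends to an isometry $\int_\Omega X_\omega\to X$, under which the two meanings of $p_S$ agree. Condition (b) of Proposition~\ref{prop_irreducible} holds by construction, and hence so does (a).
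\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_integral}, uniqueness]
By Proposition~\ref{prop_irreducible}, the two integrals have no Euclidean factor, and their Boolean algebras of factors are the measure algebras of $\Omega$ and $\Omega'$. The isometry $\Phi$ induces an isomorphism of these algebras, which is given by an isomorphism of measure classes $\theta:\Omega\to\Omega'$. Thus
$$\int_Sd_\omega^2(f,g)\dd\mu=\int_{\theta S}d_\eta^2(\Phi f,\Phi g)\dd\nu$$
for all $S$ and all sections $f,g$. Equivalently,
\begin{equation}\label{eq_similar}
d_{\theta\omega}^2(\Phi f,\Phi g)=\frac{\mathrm d\mu}{\mathrm d\theta^*\nu}(\omega)\;d_\omega^2(f,g)\qquad(\text{a.e. }\omega).
\end{equation}
Choose a countable set $\D$ of sections such that $\D$ and $\Phi\D$ are dense in almost all fibres. For almost every $\omega$, the assignment $f(\omega)\mapsto(\Phi f)(\theta\omega)$, where $f\in\D$, extends to a similarity $\varphi_\omega:X_\omega\to Y_{\theta\omega}$. For an arbitrary section $f$, the required formula follows by applying~\eqref{eq_similar} to $f$ and to all $g\in\D$.
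\end{proof}

\subsection{}
\begin{proof}[Proof of Corollary~\ref{cor_proper}]
A proper space is complete and separable, and its Hilbert factor is finite-dimensional. We claim that the measure $\mu$ of Theorem~\ref{thm_integral} is purely atomic. Otherwise there are $f,g\in\D$ such that the non-atomic part $m$ of the measure $d_\omega^2(f,g)\dd\mu$ has mass $c>0$. Choose sets $S_n$, disjoint from the atoms, with $m(S_n\triangle S_k)=c/2$ for all $n\neq k$. The points $f+p_{S_n}(g-f)$ form a bounded sequence with mutual distances $\sqrt{c/2}$, contradicting properness. Existence and uniqueness now follow from Theorem~\ref{thm_integral}.

If $X$ is geodesic, each non-compact factor is geodesic and unbounded, and so contains a point at distance one from its base-point. Infinitely many such factors would yield a bounded sequence with mutual distances $\sqrt2$.
\end{proof}

\section{Rigidity}

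\subsection{}
\begin{proof}[Proof of Corollary~\ref{cor_groups}]
The group $G_i$ preserves the factor $\delta_p$ and acts trivially on $X/\delta_p$ if and only if $\delta_p(gx,x)=0$ for all $g\in G_i$ and $x\in X$. This condition is stable under finite joins, since $\delta_{p\vee q}^2\leq\delta_p^2+\delta_q^2$, and hence under arbitrary joins by Lemma~\ref{lemma_complete}. Let $t_i$ be the largest element of $\B$ satisfying it. Since $G_i$ is normal, $t_i$ is $G$-invariant. The projections
$$p_J=\prod_{i\notin J}t_i\ \prod_{j\in J}(1-t_j)$$
define the required splitting. For any other such splitting $(q_J)$, the two conditions give $q_J\leq t_i$ for $i\notin J$ and $q_Jt_j=0$ for $j\in J$. Thus $q_J\leq p_J$, and equality follows because both families sum to $1$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{thm_induction}]
Restriction to a fundamental domain $\F$ identifies $\Ind_\Gamma^GX$ with the integral of the constant field $X$ over $\F\cong G/\Gamma$. By Proposition~\ref{prop_irreducible}, its factors correspond to the measurable subsets of $G/\Gamma$, and $G$ acts on them by translation. The same holds for $\Lambda$ and $Y$.

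Let $\Phi$ be an equivariant isometry and let $\theta:G/\Gamma\to G/\Lambda$ be as in Theorem~\ref{thm_integral}. Then $\theta$ commutes almost everywhere with each element of $G$. It therefore agrees almost everywhere with a $G$-map~\cite[B.5]{Zimmer}, and so does its inverse. Hence $\theta(g\Gamma)=ga\Lambda$ for some $a\in G$ with $\Lambda=a^{-1}\Gamma a$.

Let $\Gamma$ act on $Y$ through $\gamma\mapsto a^{-1}\gamma a$. The map sending $f$ to $g\mapsto f(ga)$ is an equivariant isometry $\Ind_\Lambda^GY\to\Ind_\Gamma^GY$. We may thus assume that $\Lambda=\Gamma$ and that $\theta$ is the identity.

Theorem~\ref{thm_integral} now provides isometries $\varphi_g:X\to Y$ for almost every $g\in\F$. Extend this family to $G$ by
\begin{equation}\label{eq_extend}
\varphi_{g\gamma^{-1}}=\gamma\,\varphi_g\,\gamma^{-1}.
\end{equation}
Then $g\mapsto\varphi_g(x)$ is measurable for each $x\in X$, and $(\Phi f)(g)=\varphi_g(f(g))$ almost everywhere on $G$ for each $f$. For $h\in G$, the identity $\Phi(hf)=h\Phi f$ reads
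$$\varphi_g\big(f(h^{-1}g)\big)=\varphi_{h^{-1}g}\big(f(h^{-1}g)\big)\qquad(\text{a.e. }g).$$
Letting $f$ range over a countable family which is dense in every fibre, we obtain $\varphi_{h^{-1}g}=\varphi_g$ for almost every $g$. By Fubini's theorem and the separability of $X$ and $Y$, the family $\varphi_g$ is almost everywhere equal to a single isometry $\varphi$. It is $\Gamma$-equivariant by~\eqref{eq_extend}.
\end{proof}

\section*{Appendix: Square Roots}

We prove Theorem~\ref{thm_Ulam}. Both parts come down to finding a perfect matching in a regular bipartite graph. Such a matching always exists, but it cannot always be chosen measurably.

\begin{proof}[Proof of (i)]
Write $X=\R^k\times\prod_{i\in I}(X_i,o_i)$ and $Y=\R^l\times\prod_{j\in J}(Y_j,o'_j)$ as in Corollary~\ref{cor_proper}. By Theorems~\ref{thm_main} and~\ref{thm_integral}, an isometry $X^n\to Y^n$ forces $k=l$. It also yields a bijection $I\times\{1,\ldots,n\}\to J\times\{1,\ldots,n\}$ and isometries between the corresponding factors.

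We view this as an $n$-regular bipartite multigraph on $I\sqcup J$, in which each edge $\epsilon$ from $i$ to $j$ carries an isometry $\varphi_\epsilon:X_i\to Y_j$. Since the base-point of $X^n$ is mapped to a point of $Y^n$, the sum of the numbers $d^2(\varphi_\epsilon(o_i),o'_j)$ over all edges is finite. By K\"onig's theorem, which holds for infinite $n$-regular bipartite multigraphs, there is a perfect matching. The isometries $\varphi_\epsilon$ along this matching assemble into an isometry $X\to Y$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $D$ be the group of isometries of $\R$ preserving $\Z$. It is generated by the reflections $\rho(t)=-t$ and $\sigma(t)=1-t$. Let $\Omega$ be the space of subsets of $\Z$, with the Bernoulli measure $\mu$ of parameter $1/2$. The $D$-action preserves $\mu$, and the unit translation is ergodic. After removing an invariant null set, the action is free.

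For $\omega\in\Omega$, let $T_\omega$ be the tree obtained from $\R$ by attaching a segment of length one at each point of $\omega$. These trees form a field: for $\D$, take the nearest point projections to $T_\omega$ of the rational points of $T_\Z$. Each $T_\omega$ is irreducible, since a tree contains no Euclidean rectangle, and is not isometric to $\R$. Every $g\in D$ defines an isometry $T_\omega\to T_{g\omega}$. Every similarity between two of these trees is of this form, because it must preserve the unique line and the attached segments.

Choose Borel fundamental domains $A$ for $\rho$ and $B$ for $\sigma$ in $\Omega$, and set
$$X=\int_AT_\omega\dd\mu(\omega),\qquad Y=\int_BT_\omega\dd\mu(\omega).$$
These spaces are complete and separable. They are CAT(0), being convex in $L^2(A,T_\Z)$ and $L^2(B,T_\Z)$ respectively. The reflection $\rho$ induces an isometry from $X$ to the integral over $\rho A$. Likewise, $\sigma$ induces an isometry from $Y$ to the integral over $\sigma B$. Hence
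$$X\times X\ \cong\ \int_\Omega T_\omega\dd\mu(\omega)\ \cong\ Y\times Y.$$

Suppose for a contradiction that there is an isometry $\Phi:X\to Y$. By Theorem~\ref{thm_integral}, there are a measure-preserving isomorphism $\theta:A\to B$ and elements $g_\omega\in D$, depending measurably on $\omega$, with $\theta\omega=g_\omega\omega$. Applying $\Phi$ to the section $0$, we find
\begin{equation}\label{eq_moment}
\int_A|g_\omega(0)|^2\dd\mu(\omega)<\infty.
\end{equation}

We translate this into a matching on the line; from now on, invariant null sets are ignored. Fix $\omega\in\Omega$. For $n\in\Z$ there is a unique $h\in D$ with $h(n)=0$ and $h\omega\in A$. For $m\in\Z+\frac12$ there is a unique $k\in D$ with $k(m)=\frac12$ and $k\omega\in B$. The maps $n\mapsto h\omega$ and $m\mapsto k\omega$ are bijections onto $D\omega\cap A$ and $D\omega\cap B$ respectively. Therefore the rule
$$M_\omega(n)=m\quad\Longleftrightarrow\quad\theta(h\omega)=k\omega$$
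defines a bijection $M_\omega:\Z\to\Z+\frac12$, and $M_{g\omega}=gM_\omega g^{-1}$ for all $g\in D$. For $\omega\in A$ we have $M_\omega(0)=g_\omega^{-1}(\frac12)$. Hence $|M_\omega(0)|$ is integrable over $\Omega$ by~\eqref{eq_moment}.

For $t\notin\frac12\Z$, define the flux through $t$ by
$$F_t(\omega)=\#\{n: n<t<M_\omega(n)\}-\#\{n: M_\omega(n)<t<n\}.$$
Both sets are almost surely finite, because the expected size of their union is at most
$$\sum_{n\in\Z}\mu\big\{\omega:|M_\omega(0)|>|n-t|\big\}<\infty.$$
As $t$ increases, the flux rises by one at each integer and drops by one at each point of $\Z+\frac12$. Thus
$$F_{t+1}=F_t,\qquad F_{-1/4}=F_{1/4}-1.$$
The first identity and the equivariance of $M$ show that $F_{1/4}$ is invariant under the unit translation of $\Omega$. By ergodicity, it is almost surely equal to some integer $c$. On the other hand, equivariance under $\rho$ gives $F_{-1/4}(\rho\omega)=-F_{1/4}(\omega)$. We conclude that $c-1=-c$, which is impossible.
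\end{proof}

\end{document}
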